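\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\bP{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The Zarankiewicz problem for semi-algebraic graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fox, Pach, Sheffer, Suk and Zahl proved that a $K_{s,s}$-free semi-algebraic graph on $n$ points of $\bR^d$ has at most $n^{2-2/(d+1)+o(1)}$ edges. Whether this exponent is optimal for $d\geq 3$ has remained open. For $k$-uniform hypergraphs with no $K_{s,\dots,s}$, the best known exponent is $k-\frac{k}{(k-1)d+1}$, due to Do.

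We determine the optimal exponent in every dimension and every uniformity. A $K_{s,\dots,s}$-free semi-algebraic $k$-uniform hypergraph in $\bR^d$ with parts of size $n$ has
$$O\left(s^{\frac{2}{d+1}}\,n^{k-\frac{2}{d+1}}\log (2n/s)\right)$$
edges, which is a power improvement for all $k\geq 3$ and $d\geq 2$. We also give examples with $\Omega(s^{2/(d+1)}n^{k-2/(d+1)-7/s})$ edges. So no smaller exponent holds for all $s$, for graphs or for hypergraphs. It follows that the optimal exponent in the density theorem for semi-algebraic hypergraphs is $(d+1)/2$. Finally, for all $m,n$ and $d$, we find the order of magnitude of the maximum number of incidences between $m$ points and $n$ hyperplanes in $\bR^d$ with no $K_{2,2}$.
\end{abstract}

\section{Introduction}

Zarankiewicz's problem asks how many edges a bipartite graph can have without containing the complete bipartite graph $K_{s,s}$. For graphs coming from real geometry, the answer is often much smaller than in general. The first example is the Szemer\'edi--Trotter theorem \cite{SzT}. The incidence graph of $n$ points and $n$ lines in $\bR^2$ has $O(n^{4/3})$ edges, although a $K_{2,2}$-free graph of this size can have $\Omega(n^{3/2})$.

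Semi-algebraic graphs and hypergraphs give a common setting for such results; see the survey \cite{Smo}. Let $H$ be a $k$-partite $k$-uniform hypergraph, or \emph{$k$-graph} for short, with finite parts $P_1,\dots,P_k\subset\bR^d$. It is \emph{semi-algebraic of complexity $t$} if there are $t$ real polynomials of degree at most $t$ in $kd$ variables whose signs at $(x_1,\dots,x_k)\in P_1\times\dots\times P_k$ determine whether this tuple is an edge. We write $e(H)$ for the number of edges and call $e(H)/\prod_i|P_i|$ the \emph{density} of $H$. The complete $k$-graph with parts of size $s$ is denoted by $K_{s,\dots,s}$. Throughout the paper $d,k\geq2$, and logarithms are to base $2$.

\subsection{Semi-algebraic graphs and hypergraphs}

Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ} showed that a $K_{s,s}$-free semi-algebraic graph in $\bR^d$ with parts of sizes $m$ and $n$ has
\begin{equation}\label{eq:FPSSZ}
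O_{d,t,s,\eps}\left((mn)^{\frac{d}{d+1}+\eps}+m+n\right)
\end{equation}
edges for every $\eps>0$. Up to the $\eps$, this contains the point-hyperplane incidence bound of Apfelbaum and Sharir \cite{AS}. Do \cite{Do} extended the result to hypergraphs. For $K_{s,\dots,s}$-free $k$-graphs with parts of size $n$, the bound in \cite{Do} is
\begin{equation}\label{eq:Do}
O_{d,k,t,s,\eps}\left(n^{k-\frac{k}{(k-1)d+1}+\eps}\right).
\end{equation}
Tidor and Yu \cite{TY} later removed the $\eps$ from both estimates and made the dependence on $s$ polynomial.

Much less is known about optimality. Milojevi\'c, Sudakov and Tomon \cite{MST} solved the corresponding problem for algebraic graphs over arbitrary fields, where the answer for $m=n$ is $\Theta(n^{2-1/d})$. As they point out, the real bound (\ref{eq:FPSSZ}) was known to be tight only in the plane. Here we show that the exponent in (\ref{eq:FPSSZ}) is the correct one in every dimension. On the other hand, the exponent in (\ref{eq:Do}) is too large for every $k\geq3$, and we find the correct value.

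\begin{theorem}\label{thm:symmetric}
Let $1\leq s\leq n$. Every $K_{s,\dots,s}$-free semi-algebraic $k$-graph $H$ of complexity $t$ in $\bR^d$ with parts of size $n$ satisfies
$$e(H)=O_{d,k,t}\left(s^{\frac{2}{d+1}}\,n^{k-\frac{2}{d+1}}\log\frac{2n}{s}\right).$$
If $s\geq 2d+2$, then there is such a $k$-graph of complexity $2$ with
$$e(H)=\Omega_d\left(s^{\frac{2}{d+1}}\,n^{k-\frac{2}{d+1}-\frac7s}\right).$$
\end{theorem}

Thus $k-\frac{2}{d+1}$ is the infimum of the exponents that are valid for all fixed $s$ and $t$. When $s\geq\log n$, the factor $n^{-7/s}$ is bounded below, so the dependence on $s$ is also optimal up to the logarithm. For triples of points in the plane, the theorem replaces the exponent $12/5$ by $7/3$. For large $k$ and $d$, it almost doubles the saving over the trivial exponent $k$, from about $1/d$ to about $2/d$.

For parts of different sizes, it turns out that only the two smallest parts matter.

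\begin{theorem}\label{thm:upper}
Let $1\leq s\leq n_1\leq n_2\leq\dots\leq n_k$. Every $K_{s,\dots,s}$-free semi-algebraic $k$-graph of complexity $t$ in $\bR^d$ with parts of sizes $n_1,\dots,n_k$ has density
$$O_{d,k,t}\left(\left(\Big(\frac{s^2}{n_1n_2}\Big)^{\frac1{d+1}}+\frac{s}{n_1}\right)\log\frac{2n_1}{s}\right).$$
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $2d+2\leq s\leq n_1\leq n_2\leq\dots\leq n_k$. There is a $K_{s,\dots,s}$-free semi-algebraic $k$-graph of complexity $2$ in $\bR^d$ with parts of sizes $n_1,\dots,n_k$ and density
$$\Omega_d\left(n_2^{-7/s}\Big(\frac{s^2}{n_1n_2}\Big)^{\frac1{d+1}}+\frac{s}{n_1}\right).$$
\end{theorem}

To prove the upper bound, we cut $P_1\times\dots\times P_k$ into cubes of side $O(s)$, almost all of which are nearly homogeneous. The cubes do not come from one partition of each part. Instead, the partition of each part depends on the approximate location of the other $k-1$ coordinates.

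The construction uses random points and random thin slabs. This idea goes back to the range searching lower bounds of Chazelle \cite{Ch} and of Chazelle and Rosenberg \cite{CR}. We use a symmetric version of it, in which a determinant identity rules out $K_{s,s}$ already for constant $s$. Chan and Har-Peled \cite{CH} observed a similar link between range searching lower bounds and Zarankiewicz's problem for axis-parallel boxes.

\subsection{Complete subhypergraphs of dense hypergraphs}

The density theorem for semi-algebraic hypergraphs, proved by Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP} and by Bukh and Hubard \cite{BH}, says that a $k$-graph of density $\eps$ with parts of size $n$ contains $K_{\ell,\dots,\ell}$ with $\ell$ linear in $n$. Fox, Pach and Suk \cite{FPS} showed that $\ell/n$ can be taken polynomial in $\eps$. The regularity lemma of Tidor and Yu \cite{TY}, which has an optimal number of parts, gives $\ell=\Omega(\eps^dn)$. Our results determine the correct power of $\eps$.

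\begin{corollary}\label{cor:density}
Let $0<\eps<1$. Every semi-algebraic $k$-graph of complexity $t$ in $\bR^d$ with parts of size $n$ and density at least $\eps$ contains $K_{\ell,\dots,\ell}$ with
$$\ell=\Omega_{d,k,t}\left(\Big(\frac{\eps}{\log(2/\eps)}\Big)^{\frac{d+1}{2}}n\right).$$
For all sufficiently large $n$, there are such $k$-graphs of complexity $2$ in which every $K_{\ell,\dots,\ell}$ has $\ell=O_d(\eps^{\frac{d+1}{2}}n)$.
\end{corollary}

\subsection{Point-hyperplane incidences}

When $s$ is small compared to $d$, one can do better than (\ref{eq:FPSSZ}). The point-variety bound of \cite{FPSSZ} shows that $m$ points and $n$ hyperplanes in $\bR^d$ have $O(m^{\frac{2d-2}{2d-1}+\eps}n^{\frac{d}{2d-1}}+m+n)$ incidences if any two points lie on a bounded number of the hyperplanes. Sheffer \cite{She} showed that this is essentially tight for a particular relation between $m$ and $n$, provided that this bounded number is large. For $d=3$, see also Brass and Knauer \cite{BK}. We are not aware of an earlier $K_{2,2}$-free example, in any dimension, that exceeds the Szemer\'edi--Trotter bound. We solve the $K_{2,2}$-free problem for all values of the parameters. By duality, it is enough to consider $m\leq n$.

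\begin{theorem}\label{thm:K22}
Let $m\leq n$. The maximum number of incidences between $m$ points and $n$ hyperplanes in $\bR^d$ whose incidence graph is $K_{2,2}$-free is
$$\Theta_d\left(m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}+n\right).$$
The upper bound holds for all $K_{2,2}$-free semi-algebraic graphs of complexity $t$ in $\bR^d$ with parts of sizes $m$ and $n$, with a constant depending also on $t$.
\end{theorem}

For $m=n$ the answer is $\Theta_d(n^{\frac32-\frac1{4d-2}})$. So, as $d$ grows, real incidence graphs come arbitrarily close to the exponent $3/2$ of finite projective planes.

\medskip
\noindent\textbf{Paper organization:} Section~\ref{sec:partitions} collects the tools from polynomial partitioning and outlines the main argument for triples in the plane. In Section~\ref{sec:main} we prove Theorems~\ref{thm:upper} and~\ref{thm:lower}, which together imply Theorem~\ref{thm:symmetric}, and we deduce Corollary~\ref{cor:density}. Theorem~\ref{thm:K22} is proved in Section~\ref{sec:K22}. We end with the questions that remain.

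\section{Polynomial partitions and illustration in the plane}\label{sec:partitions}

From now on, implied constants depend only on $d$, $k$ and $t$. We write $Z(g)$ for the real zero set of a polynomial $g$. The \emph{cells} of $g$ are the connected components of the complement of $Z(g)$. The first part of the next lemma is the classical Milnor--Thom bound. For the second part, see \cite{BB} or \cite[Theorem A.2]{SoT}.

\begin{lemma}\label{lem:cells}
Let $D\geq1$, and let $g$ be a nonzero polynomial of degree at most $D$ on $\bR^N$. Then $g$ has $O_N(D^N)$ cells. If $f$ is a nonzero polynomial of degree at most $\Delta$, then $Z(f)$ meets $O_{N,\Delta}(D^{N-1})$ of them.
\end{lemma}

It is convenient to have no points on the zero set of a partitioning polynomial. We arrange this by a perturbation; Rubin \cite{Ru} uses perturbations for a similar purpose. Call a finite set in $\bR^d$ \emph{generic} if all the coordinates of its points are algebraically independent over $\mathbb{Q}$.

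\begin{lemma}\label{lem:generic}
Every semi-algebraic $k$-graph of complexity $t$ in $\bR^d$ has a representation with the following properties. The parts $P_1,\dots,P_k$ are generic. The edges are determined by the signs of a set $\cF$ of at most $2t$ polynomials of degree at most $t$, none of which has a zero in $P_1\times\dots\times P_k$.
\end{lemma}
\begin{proof}
Choose $\eta>0$ smaller than all nonzero absolute values that the defining polynomials take on $P_1\times\dots\times P_k$. On this set, the sign of a defining polynomial $f$ is determined by the signs of $f+\eta$ and $f-\eta$, and neither of these vanishes. These signs are unchanged by a small perturbation of the points, so we may make the parts generic.
\end{proof}

For generic sets, the partitioning theorem of Guth and Katz \cite{GK} takes the following form.

\begin{lemma}\label{lem:partition}
There is a constant $C_d$ such that the following holds. For every generic $X\subset\bR^d$ and every real $r\geq1$, there is a nonzero polynomial of degree at most $C_dr$ that has no zeros in $X$, and whose cells each contain at most $\lceil |X|/r^d\rceil$ points of $X$.
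\end{lemma}
\begin{proof}
Let $J=\lceil d\log r\rceil$. We choose polynomials $g_1,\dots,g_J$ in turn. Suppose that the signs of $g_1,\dots,g_{j-1}$ split $X$ into $2^{j-1}$ classes. By the polynomial ham sandwich theorem, there is a nonzero $g_j$ of degree at most $D=O(2^{j/d})$ that is positive on at most half of each class and negative on at most half of each class.

Since $X$ is generic, any set of at most $\binom{D+d}{d}$ of its points imposes independent conditions on polynomials of degree at most $D$. Hence $g_j$ has fewer than $\binom{D+d}{d}$ zeros in $X$, and some polynomial of degree at most $D$ takes any prescribed signs at these zeros. Adding a small multiple of such a polynomial to $g_j$, we may assume that $g_j$ has no zeros in $X$ and splits every class $A$ into parts of size at most $\lceil |A|/2\rceil$. The product $g_1\cdots g_J$ has the required properties.
\end{proof}

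Suppose that $H$ is represented as in Lemma~\ref{lem:generic}, and apply Lemma~\ref{lem:partition} to every part with the same $r$. This gives polynomials $g_1,\dots,g_k$. A \emph{box} is a product $\tau_1\times\dots\times\tau_k$, where $\tau_i$ is a cell of $g_i$. A box is \emph{crossed} if it meets $Z(f)$ for some $f\in\cF$. The boxes are exactly the cells of $g_1(x_1)\cdots g_k(x_k)$, so Lemma~\ref{lem:cells} gives
\begin{equation}\label{eq:crossed}
\#\{\text{crossed boxes}\}=O(r^{dk-1}).
\end{equation}
In a box that is not crossed, either all tuples of vertices are edges or none are. This already proves the following standard weak form of the density theorem.

\begin{lemma}\label{lem:half}
There is an integer $C_0=C_0(d,k,t)$ such that every $K_{s,\dots,s}$-free semi-algebraic $k$-graph of complexity $t$ in $\bR^d$ with parts of size $q=C_0s$ has density at most $1/2$.
\end{lemma}
\begin{proof}
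Partition the parts as above, with $r$ a large constant and $C_0\geq r^d$. By (\ref{eq:crossed}), the crossed boxes contain $O(r^{dk-1})(2q/r^d)^k\leq q^k/4$ tuples. The cells with fewer than $s$ vertices contain $O(r^ds)$ vertices in total. If $C_0$ is large enough, these vertices lie in at most $q^k/4$ tuples. Every other tuple lies in a box that is not crossed and has at least $s$ vertices on each side. Such a box contains no edge, since otherwise it would contain $K_{s,\dots,s}$.
\end{proof}

Let us outline the proof of the upper bound when $d=2$, $k=3$, $s$ is a constant and all parts have size $n$. Take $r\approx n^{1/3}$. Each part is split into about $r^2$ cells of about $r$ points, and $O(r^5)$ boxes are crossed. We want a crossed box to contain only about $r^2$ edges on average, as if its points were on a line. This gives about $r^7=n^{7/3}$ edges in total.

Fix two cells $\tau_2,\tau_3$. Every pair $(x_2,x_3)$ from these cells defines a curve in the plane containing $P_1$. Take $r$ random curves of this kind. Together with $Z(g_1)$ they still have total degree $O(r)$, so they cut the plane into $O(r^2)$ regions. On average, only $O(r)$ cells $\tau_1$ form a crossed box with $\tau_2$ and $\tau_3$, and these cells contain about $r^2$ points. With suitable constants, a typical one of these points therefore shares its region with several others. Two points in the same region are typically separated by only an $O(1/r)$ proportion of all the curves.

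So we can split each cell $\tau_1$ into small groups whose members behave almost identically towards $\tau_2\times\tau_3$. We do the same for the other two coordinates. Since every group lies inside one cell, the three groupings fit together and tile each box with small cubes. Changing one coordinate inside a cube rarely changes whether a triple is an edge, so most cubes are nearly complete or nearly empty. Lemma~\ref{lem:half} excludes the first possibility.

\section{Semi-algebraic graphs and hypergraphs}\label{sec:main}

\subsection{Grouping vertices with similar links}

We need the inequality behind Haussler's packing lemma \cite{Ha}. The packing lemma was first applied to Zarankiewicz's problem in \cite{FPSSZ}. We include the standard proof of this inequality (see \cite[Section 5.3]{Ma}), as we use it in an averaged form.

\begin{lemma}\label{lem:packing}
Let $\cS$ be a family of subsets of a nonempty finite set $Y$, with VC-dimension at most $D\geq 1$. Suppose that any two members of $\cS$ have symmetric difference of size at least $\delta|Y|$, where $\delta>0$. If $A$ consists of $M=\lceil 8D/\delta\rceil$ independent uniformly random elements of $Y$, then
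$$|\cS|\leq 2\,\bE\big|\{S\cap A:S\in\cS\}\big|.$$
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_M$ be the samples. Each $S\in\cS$ has a membership pattern in $\{0,1\}^M$. Give every pattern that occurs a weight equal to the number of sets producing it. For two such patterns that differ in exactly one coordinate, take the smaller of their weights, and let $W$ be the sum of these numbers.

Haussler, Littlestone and Warmuth \cite{HLW} proved that a set $V\subseteq\{0,1\}^M$ of VC-dimension at most $D$ spans at most $D|V|$ edges of the hypercube. So we can delete the patterns one by one, each having at most $2D$ remaining neighbours when it is deleted. Hence $W\leq 2D|\cS|$.

Now fix $y_1,\dots,y_{M-1}$, and consider a class of $b$ sets with the same pattern on these elements. The element $y_M$ splits it into parts of sizes $b_1$ and $b_2$, and
$$\bE\min\{b_1,b_2\}\geq\frac{\bE[b_1b_2]}{b}\geq\frac{\delta}{b}\binom b2=\frac{\delta(b-1)}{2}.$$
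Let $T=\bE|\{S\cap A:S\in\cS\}|$, which is at least the expected number of classes. Summing over the classes and using the symmetry of the $M$ coordinates, we get $\bE W\geq M\delta(|\cS|-T)/2\geq 4D(|\cS|-T)$. Comparing the two bounds gives $|\cS|\leq2T$.
\end{proof}

The next lemma is the main step. It is in the spirit of the spanning paths with low crossing number of Chazelle and Welzl \cite{CW}. The important feature is that the groups respect a partition fixed in advance.

\begin{lemma}\label{lem:groups}
Let $r\geq2$, let $q$ be a positive integer, and let $g$ be a nonzero polynomial on $\bR^d$ of degree at most $C_dr$. Let $X\subset\bR^d\setminus Z(g)$ be a nonempty finite set such that, in every cell of $g$, the number of points of $X$ is divisible by $q$ and at most $2qr$.

Let $Y$ be a nonempty finite set. For each $y\in Y$, let $\cF_y$ be a set of at most $2t$ polynomials of degree at most $t$ with no zeros in $X$, whose signs determine membership in a set $N(y)\subseteq X$. For $x,x'\in X$, put
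$$\dist(x,x')=\frac{|\{y\in Y: N(y)\text{ contains one of }x,x'\text{ but not the other}\}|}{|Y|}.$$
Suppose that $w$ cells of $g$ meet the zero set of some polynomial in $\bigcup_y\cF_y$. Then $X$ can be partitioned into groups of size $q$, each contained in one cell, so that
$$\sum_{U}\diam(U)=O(w+r^{d-1}\log r).$$
Here the sum is over the groups, and diameters are taken with respect to $\dist$.
\end{lemma}
\begin{proof}
Call the $w$ cells in the statement \emph{active}. Any two points of $X$ in the same inactive cell are at distance $0$, so we group these cells arbitrarily.

Let $J=\lceil\log r\rceil$. For $0\leq j\leq J$, choose in every active cell a maximal set of points of $X$ with pairwise distances at least $2^{-j}$. Let $S_j$ be the union of these sets. We claim that
\begin{equation}\label{eq:net}
|S_j|=O(w+2^jr^{d-1}).
\end{equation}

To prove this, associate with $x\in X$ its link $\{y\in Y:x\in N(y)\}$. By Lemma~\ref{lem:cells}, the links have $O(M^d)$ distinct traces on any $M$ elements of $Y$. Hence their VC-dimension is $O(1)$. Apply Lemma~\ref{lem:packing} with $\delta=2^{-j}$ in every active cell, using the same random sample $A$ of size $O(2^j)=O(r)$.

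Let $F$ be the product of all polynomials in $\bigcup_{y\in A}\cF_y$. Points of $X$ in the same cell of $gF$ have links with the same trace on $A$. Therefore $|S_j|$ is at most twice the expected number of cells of $gF$ that lie in active cells of $g$.

Consider such a cell $\Omega$ of $gF$. At most $w$ choices of $\Omega$ are whole cells of $g$. Any other $\Omega$ has a boundary point in $Z(f)$ for one of the $O(2^j)$ polynomials $f\in\bigcup_{y\in A}\cF_y$. As $\Omega$ is connected and $f$ does not vanish on it, $\Omega$ meets $Z(f^2-\eta)$ for all sufficiently small $\eta>0$. Choose one $\eta$ that works for all of the finitely many cells. Since $\deg(gF)=O(r)$, Lemma~\ref{lem:cells} shows that each of these sets $Z(f^2-\eta)$ meets $O(r^{d-1})$ cells of $gF$. This proves (\ref{eq:net}).

We now form the groups in the active cells in rounds $j=J,J-1,\dots,0$. In round $j$, assign every point that is not yet in a group to a point of $S_j$ in the same cell at distance less than $2^{-j}$. This is possible by maximality. Among the points assigned to each element of $S_j$, form as many disjoint groups of size $q$ as possible. These groups have diameter at most $2^{1-j}$, and at most $q|S_j|$ points remain after the round. After round $0$, group the remaining points of each cell arbitrarily, which is possible by divisibility.

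Round $J$ creates at most $2rw$ groups, each of diameter at most $2/r$. For every $j$, the step following round $j$ creates at most $|S_j|$ groups, each of diameter at most $2^{2-j}$. By (\ref{eq:net}),
\[\sum_U\diam(U)\leq 4w+\sum_{j=0}^J2^{2-j}|S_j|=O(w+r^{d-1}\log r).\qedhere\]
\end{proof}

To combine the groupings of different parts, we use a simple case of the Efron--Stein inequality.

\begin{lemma}\label{lem:influence}
Let $H$ be a $k$-graph of density at most $1/2$, with parts $U_1,\dots,U_k$ of size $q$. Let $T_i$ be the number of triples $(x,x',y)$, with $x,x'\in U_i$ and $y\in\prod_{l\neq i}U_l$, such that $y$ forms an edge with one of $x,x'$ but not with the other. Then $e(H)\leq (T_1+\dots+T_k)/q$.
\end{lemma}
\begin{proof}
Let $p$ be the density, and choose two independent uniformly random tuples. With probability $2p(1-p)\geq p$, exactly one of them is an edge. Turn the first tuple into the second by changing one coordinate at a time. The $i$-th step changes whether the tuple is an edge with probability $T_i/q^{k+1}$. Hence $p\leq\sum_iT_i/q^{k+1}$.
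\end{proof}

\subsection{Upper bounds for parts of equal size}

Fix $s$. Let $z(m,n)$ be the largest density of a $K_{s,\dots,s}$-free semi-algebraic $k$-graph of complexity $t$ in $\bR^d$ with $|P_1|=m$ and $|P_2|=\dots=|P_k|=n$. Put $z(n)=z(n,n)$. By averaging over induced subhypergraphs, $z(m,n)$ also bounds the density whenever $|P_1|\geq m$ and all other parts have size at least $n$. We use this monotonicity several times. We also fix the constant $K=2(2k)^3$, so that
\begin{equation}\label{eq:K}
k\,(2/K)^{1/3}=1/2.
\end{equation}

\begin{proposition}\label{prop:balanced}
There is a constant $A=A(d,k,t)$ such that $z(n)\leq A(s/n)^{\frac2{d+1}}\log(2n/s)$ for all $n\geq s$.
\end{proposition}
\begin{proof}
We use induction on $n$. Let $q=C_0s$ be as in Lemma~\ref{lem:half}, and define $r$ by $n=qr^{d+1}$. We may assume that $r$ exceeds a large constant that does not depend on $A$. Otherwise $n/s$ is bounded, and the statement holds for large $A$.

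Let $H$ be a $k$-graph of density $z(n)$ as above, represented as in Lemma~\ref{lem:generic}. Apply Lemma~\ref{lem:partition} with parameter $r$ to each $P_i$, and call the resulting polynomial $g_i$. Each of its $O(r^d)$ cells contains at most $2qr$ points of $P_i$.

First, delete fewer than $q$ points from every cell so that the number of remaining points is divisible by $q$. Each part loses $O(qr^d)=O(n/r)\leq n/K$ points. Put $n'=\lceil n/K\rceil$, so that $s\leq n'\leq 2n/K$. Enlarging each deleted set to size $n'$ and using monotonicity, we see that at most $kn'n^{k-1}z(n')$ edges are lost. Let $H'$ be the remaining $k$-graph, with parts $P_1',\dots,P_k'$. We show that
\begin{equation}\label{eq:main}
e(H')=O(n^kr^{-2}\log r).
\end{equation}

Fix an index $i$ and a product $B=\prod_{l\neq i}\tau_l$, where $\tau_l$ is a cell of $g_l$. Let $Y_{i,B}=B\cap\prod_{l\neq i}P'_l$, and assume that this set is nonempty. Let $w_{i,B}$ be the number of cells of $g_i$ that form a crossed box together with $B$.

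Apply Lemma~\ref{lem:groups} with $X=P_i'$, $g=g_i$ and $Y=Y_{i,B}$. Here $N(y)$ is the set of vertices that form an edge with $y$, and $\cF_y$ is obtained by substituting $y$ into the polynomials of $\cF$. We get a partition $\mathcal{U}_{i,B}$ of $P_i'$ into groups of size $q$, each inside a cell of $g_i$, such that
\begin{equation}\label{eq:diam}
\sum_{U\in\mathcal{U}_{i,B}}\diam_{i,B}(U)=O(w_{i,B}+r^{d-1}\log r).
\end{equation}
The subscripts indicate that distances are measured with respect to $Y_{i,B}$.

Now take a box $\tau_1\times\dots\times\tau_k$ that contains a tuple of vertices of $H'$, and write $B_i=\prod_{l\neq i}\tau_l$. For every $i$, the groups of $\mathcal{U}_{i,B_i}$ lying in $\tau_i$ partition $P_i'\cap\tau_i$. Taking products, we partition the tuples in the box into \emph{cubes} $U_1\times\dots\times U_k$ of side $q$. By Lemma~\ref{lem:half}, every cube has density at most $1/2$, so Lemma~\ref{lem:influence} applies to it.

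Fix $i$ and $U_i$, and let the other sides of the cube vary within the box. The products $\prod_{l\neq i}U_l$ then partition $Y_{i,B_i}$. So the sum of $T_i$ over these cubes equals
$$|Y_{i,B_i}|\sum_{x,x'\in U_i}\dist_{i,B_i}(x,x')\leq q^2|Y_{i,B_i}|\diam_{i,B_i}(U_i).$$
Summing over all groups, indices and boxes gives
$$e(H')\leq q\sum_{i=1}^k\sum_B|Y_{i,B}|\sum_{U\in\mathcal{U}_{i,B}}\diam_{i,B}(U).$$
We have $|Y_{i,B}|\leq(2qr)^{k-1}$. For each $i$ there are $O(r^{d(k-1)})$ choices of $B$, and $\sum_Bw_{i,B}=O(r^{dk-1})$ by (\ref{eq:crossed}). Hence (\ref{eq:diam}) yields
$$e(H')=O\big(q^kr^{k-1}\cdot r^{dk-1}\log r\big).$$
Since $n^k=q^kr^{dk+k}$, this is (\ref{eq:main}).

Adding back the deleted edges, we obtain
$$z(n)\leq O(r^{-2}\log r)+k\,\frac{n'}{n}\,z(n').$$
Write $\psi=(s/n)^{\frac2{d+1}}\log(2n/s)$. The first term is $O(\psi)$, with a constant independent of $A$. By induction, the second term is at most $k(n'/n)^{1-\frac{2}{d+1}}A\psi$. This is at most $A\psi/2$ by (\ref{eq:K}), because $1-\frac2{d+1}\geq\frac13$. Thus $z(n)\leq A\psi$ if $A$ is large enough.
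\end{proof}

\subsection{Upper bounds for parts of different sizes}

The general case reduces to Proposition~\ref{prop:balanced} by partitioning all parts except the smallest one. Partitions of this kind are also used in \cite{Do,FPSSZ,TY}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By monotonicity, it is enough to bound $z(m,n)$ for $s\leq m\leq n$. Put $\lambda=\log(2m/s)$ and $\rho=(n/m)^{1/(d-1)}$, so that $n/\rho^d=m/\rho$. Let $C_1$ be a large constant. We claim that there is a constant $A'$ such that
\begin{equation}\label{eq:unbalanced}
z(m,n)\leq A'\lambda\Big(\frac{s^2}{mn}\Big)^{\frac1{d+1}}\qquad\text{whenever } \frac m\rho\geq C_1s.
\end{equation}

This implies the theorem. Indeed, if $m<C_1s$, there is nothing to prove. If $m/\rho<C_1s\leq m$, let $n_0=\lfloor m(m/(C_1s))^{d-1}\rfloor$. Then $m\leq n_0\leq n$, and (\ref{eq:unbalanced}) gives $z(m,n)\leq z(m,n_0)=O(\lambda s/m)$.

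We prove (\ref{eq:unbalanced}) for fixed $m$ by induction on $n$. If $n\leq Km$, it follows from $z(m,n)\leq z(m)$ and Proposition~\ref{prop:balanced}. So assume that $n>Km$, and put $n'=\lceil n/K\rceil$. Then $m\leq n'\leq 2n/K$, and the induction hypothesis applies to $(m,n')$.

Take an extremal $k$-graph, represented as in Lemma~\ref{lem:generic}. Apply Lemma~\ref{lem:partition} with parameter $\rho$ to each of $P_2,\dots,P_k$. Every cell contains at most $u=\lceil m/\rho\rceil$ points, where $s\leq u\leq m$. We count three kinds of edges.

First, consider the cells with fewer than $s$ points. In each part they contain $O(s\rho^d)=O(n/C_1)\leq n/K$ points. By induction and (\ref{eq:K}), the edges meeting these points contribute at most
$$k\,\frac{n'}{n}\,z(m,n')\leq\frac{A'}2\lambda\Big(\frac{s^2}{mn}\Big)^{\frac1{d+1}}$$
to the density.

Next, let $B=\tau_2\times\dots\times\tau_k$ be a product of cells with at least $s$ points each. Let $X_B$ be the set of $x\in P_1$ for which $Z(f(x,\cdot))$ meets $B$ for some $f\in\cF$. A vertex of $P_1\setminus X_B$ forms an edge with all tuples in $B$ or with none of them, and fewer than $s$ vertices do the former. Over all $B$, these edges contribute at most $s/m$ to the density. As $\rho\leq m/s$, we have $s/m\leq(s^2/(mn))^{1/(d+1)}$.

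Finally, consider the edges in the sets $X_B\times B$. The polynomials $f(x,\cdot)$ are nonzero, so Lemma~\ref{lem:cells} gives $\sum_B|X_B|=O(m\rho^{d(k-1)-1})$. Split each $X_B$ into $\lceil|X_B|/u\rceil$ sets of size at most $u$. This covers the remaining edges by $O(\rho^{d(k-1)})$ induced subhypergraphs with parts of size at most $u$. Each can be enlarged to one with parts of size exactly $u$, so it has at most $u^kz(u)$ edges. By Proposition~\ref{prop:balanced}, their contribution to the density is
$$O\left(\frac{\rho^{d(k-1)}u^kz(u)}{mn^{k-1}}\right)=O\left(\frac{\lambda}{\rho}\Big(\frac{s\rho}{m}\Big)^{\frac2{d+1}}\right)=O\left(\lambda\Big(\frac{s^2}{mn}\Big)^{\frac1{d+1}}\right).$$
Adding the three contributions proves (\ref{eq:unbalanced}) for large enough $A'$.
\end{proof}

\subsection{Constructions}

Let $\Omega=[0,1]^{d-1}\times[-d,d]$. For $x\in\bR^d$, write $\hat x=(x,1)\in\bR^{d+1}$. The following Heilbronn-type lemma says that, in a random set, any $s$ points span a simplex of reasonably large volume. It is a variant of an observation of Chazelle \cite{Ch}.

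\begin{lemma}\label{lem:volume}
Let $d+2\leq s\leq N\leq n$, and put
$$\sigma=s-d-1,\qquad V_N=\frac{\sigma}{e2^dN}\,n^{-(d+3)/\sigma}.$$
Choose $N$ points of $\Omega$ independently and uniformly at random. With probability at least $1-n^{-2}$, any $s$ of them include points $x_0,\dots,x_d$ with $|\det(\hat x_0,\dots,\hat x_d)|>V_N$.
\end{lemma}
\begin{proof}
Almost surely, any $d+1$ of the points are affinely independent. Suppose that some $s$ points violate the conclusion, and choose $x_0,\dots,x_d$ among them to maximize the absolute value of the determinant. By Cramer's rule, the other $\sigma$ points have barycentric coordinates in $[-1,1]$ with respect to $x_0,\dots,x_d$. So they lie in the parallelepiped
$$x_0+\sum_{i=1}^d[-1,1]\cdot(x_i-x_0),$$
whose volume is $2^d|\det(\hat x_0,\dots,\hat x_d)|\leq 2^dV_N$. The volume of $\Omega$ is at least $1$. By the union bound, the failure probability is at most
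\[N^{d+1}\binom{N}{\sigma}(2^dV_N)^\sigma\leq n^{d+1}\left(\frac{e2^dNV_N}{\sigma}\right)^\sigma=n^{-2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
It is enough to treat $k=2$. Given a $K_{s,s}$-free graph on $P_1\cup P_2$, declare $(x_1,\dots,x_k)$ to be an edge whenever $x_1x_2$ is. The resulting $k$-graph is $K_{s,\dots,s}$-free and has the same density and complexity.

Put $m=n_1$ and $n=n_2$. For points $x=(u,a)$ and $y=(v,b)$ of $\bR^{d-1}\times\bR$, let
$$M(x,y)=\langle u,v\rangle+a+b.$$
Then $M(x,y)=\hat x^{T}\Pi\hat y$, where $\Pi$ is the permutation matrix exchanging the last two coordinates. Define $\delta>0$ by $(d+1)!\,\delta^{d+1}=V_mV_n$, and note that $\delta\leq1$. Let $P_1$ and $P_2$ consist of $m$ and $n$ independent uniformly random points of $\Omega$. Join $x\in P_1$ and $y\in P_2$ if $|M(x,y)|\leq\delta$. This graph $G$ is semi-algebraic of complexity $2$.

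Let $\mathcal{E}$ be the event that both sets satisfy the conclusion of Lemma~\ref{lem:volume}. We claim that $G$ is $K_{s,s}$-free when $\mathcal{E}$ holds. Otherwise, choose $x_0,\dots,x_d$ and $y_0,\dots,y_d$ from the two sides of a $K_{s,s}$ as in the lemma. Then
$$\left|\det\big(M(x_i,y_j)\big)_{i,j=0}^d\right|=|\det(\hat x_0,\dots,\hat x_d)|\cdot|\det(\hat y_0,\dots,\hat y_d)|>V_mV_n=(d+1)!\,\delta^{d+1}.$$
This is impossible, since all entries of the matrix have absolute value at most $\delta$.

Next, we count the edges. With probability $1/(2d)$ we have $b\in[0,1]$, and then $\langle u,v\rangle+b\in[0,d]$. In this case, the values $a\in[-d,d]$ that give an edge include an interval of length $\delta$. So each pair is an edge with probability at least $\delta/(4d^2)$, and
$$\bE\big[e(G)\mathbf{1}_{\mathcal{E}}\big]\geq\frac{\delta mn}{4d^2}-mn\cdot 2n^{-2}\geq\frac{\delta mn}{4d^2}-2.$$
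Hence some outcome is $K_{s,s}$-free and has at least $\delta mn/(4d^2)-2$ edges. Since $\sigma\geq s/2$ and $d\geq2$, we have $\frac{2(d+3)}{(d+1)\sigma}\leq\frac7s$. Therefore
$$\delta=\Omega_d\left(n^{-7/s}\Big(\frac{s^2}{mn}\Big)^{\frac1{d+1}}\right).$$

There is also a $K_{s,s}$-free graph with $(s-1)n$ edges defined by one linear inequality: join $s-1$ points of $P_1$ lying in a halfspace to all of $P_2$, and put the other points of $P_1$ outside the halfspace. The denser of the two graphs has the required density.
\end{proof}

\subsection{Complete subhypergraphs of dense hypergraphs}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $\ell\geq1$ be the largest integer for which the $k$-graph contains $K_{\ell,\dots,\ell}$. We may assume that $\ell<n$. Put $s=\ell+1\leq2\ell$ and $x=n/s\geq 1$. Proposition~\ref{prop:balanced} gives
$$\eps\leq Ax^{-\frac2{d+1}}\log(2x).$$
Since $\log(2x)=O(x^{1/(d+1)})$, we get $x=O(\eps^{-(d+1)})$, and so $\log(2x)=O(\log(2/\eps))$. Substituting this back gives $x=O\big((\log(2/\eps)/\eps)^{(d+1)/2}\big)$, which is the first statement.

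For the second statement, let $s=\lceil C\eps^{(d+1)/2}n\rceil$ with a large constant $C=C(d)$. If $s>n$, the complete $k$-graph will do. Otherwise, for large $n$ we have $s\geq\max\{2d+2,\log n\}$. Theorem~\ref{thm:lower} then gives a $K_{s,\dots,s}$-free $k$-graph of density $\Omega_d((s/n)^{2/(d+1)})$, which is at least $\eps$ if $C$ is large enough.
\end{proof}

\section{Point-hyperplane incidences}\label{sec:K22}

In this section we prove Theorem~\ref{thm:K22}. Given $m\leq n$, set
$$R=(m^2/n)^{\frac1{2d-1}},\qquad Q=(n^d/m)^{\frac1{2d-1}}.$$
Then $m=R^dQ$, $n=RQ^2$ and $R^{d-1}\leq Q$. The main term in the theorem is
$$I=m^{\frac{2d-2}{2d-1}}n^{\frac{d}{2d-1}}=R^dQ^2=nR^{d-1}=m^2/R^d.$$

\subsection{Proof of the upper bound}

This is the usual partitioning argument, and Lemma~\ref{lem:generic} lets us avoid the loss of $\eps$. After a rotation no hyperplane is vertical, so a point-hyperplane incidence graph is semi-algebraic in $\bR^d$.

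Let $G$ be any $K_{2,2}$-free semi-algebraic graph with $|P_1|=m$ and $|P_2|=n$, represented as in Lemma~\ref{lem:generic}. Any two vertices have at most one common neighbour, and $a\leq1+\binom a2$ for all integers $a\geq0$. So a set $L\subseteq P_1$ meets at most $n+\binom{|L|}2$ edges. In particular, we are done if $n\geq m^2$. Assume therefore that $R\geq1$.

Apply Lemma~\ref{lem:partition} to $P_1$ with parameter $R$. Each cell contains at most $2m/R^d$ points. Consider an edge $xy$ with $x\in P_1$, and let $\tau$ be the cell containing $x$. There are three possibilities.
\begin{itemize}
\item The vertex $y$ has another neighbour in $\tau$. The number of such edges is at most the number of ordered pairs of points in a common cell, which is at most $2m^2/R^d=2I$.
\item The point $x$ is the only neighbour of $y$ in $\tau$, but $\tau$ contains another point of $P_1$. Then $Z(f(\cdot,y))$ meets $\tau$ for some $f\in\cF$. By Lemma~\ref{lem:cells}, there are $O(nR^{d-1})=O(I)$ such edges.
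\item The point $x$ is alone in its cell. There are $O(R^d)$ such points, and they meet $O(n+R^{2d})$ edges. Since $R^{3d}\leq m^{3d/(2d-1)}\leq m^2$, we have $R^{2d}\leq I$.
\end{itemize}
Altogether $e(G)=O(I+n)$. \qed

\subsection{Construction}

The idea is to start from the lines of the plane over a prime field and write the first coordinate of each point in base $r$. The equation of a line then becomes a linear equation in the digits, and its integer values lie in a short interval.

\begin{lemma}\label{lem:digits}
Let $r$ be a positive integer and let $p\geq r^{d-1}$ be a prime. There are $dr^dp$ points and $rp^2$ hyperplanes in $\bR^d$ whose incidence graph is $K_{2,2}$-free and has $r^dp^2$ edges.
\end{lemma}
\begin{proof}
Take all points $(x,z)$ with $x\in\{0,\dots,r-1\}^{d-1}$ and $z\in\{0,\dots,drp-1\}$. For each $\beta\in\{0,\dots,p-1\}$, define $b(\beta)\in\{0,\dots,p-1\}^{d-1}$ by
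$$b(\beta)_i\equiv\beta r^{i-1}\pmod p.$$
Take the hyperplanes
$$z=\langle b(\beta),x\rangle+c,\qquad \beta\in\{0,\dots,p-1\},\quad c\in\{0,\dots,rp-1\}.$$
They are distinct because $b(\beta)_1=\beta$. Each of them contains exactly one of our points for every $x$, so there are $r^dp^2$ incidences.

Suppose that two distinct points $(x,z)$ and $(x',z')$ both lie on the hyperplanes given by $(\beta,c)$ and $(\beta',c')$. Then $x\neq x'$ and $\langle b(\beta)-b(\beta'),x-x'\rangle=0$. Reducing modulo $p$, we get
$$(\beta-\beta')\sum_{i=1}^{d-1}(x_i-x_i')r^{i-1}\equiv0\pmod p.$$
The sum is the difference of two distinct integers in $[0,r^{d-1})$, so it is not divisible by $p$. Hence $\beta=\beta'$, and then $c=c'$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:K22}. One can always get $n$ incidences by taking $n$ hyperplanes through one of the points that avoid the others. This suffices if $R\leq4d$, since then $I=O(n)$.

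If $R>4d$, let $r=\lfloor R/(4d)\rfloor$ and choose a prime $p\in[Q/2,Q]$. Then $r^{d-1}\leq Q/(4d)\leq p$, $dr^dp\leq m$ and $rp^2\leq n$. Lemma~\ref{lem:digits} gives $r^dp^2=\Omega_d(I)$ incidences. Adding points and hyperplanes that create no new incidences brings their numbers to exactly $m$ and $n$. \qed

\section{Concluding remarks}

We have found the optimal exponent in the Zarankiewicz problem for semi-algebraic $k$-graphs in $\bR^d$, but two smaller gaps remain. The first is the logarithm in Theorem~\ref{thm:upper}. It is not needed for graphs \cite{TY}. In our proof it comes only from the $O(\log r)$ rounds of Lemma~\ref{lem:groups}, and we do not know whether it is necessary for $k\geq3$.

The second gap is the factor $n^{-7/s}$ in the construction. For $d=2$ and fixed $s\geq2$, extremal point-line configurations show that it can be dropped. For $d\geq3$, Theorem~\ref{thm:K22} shows that the exponent for graphs does depend on $s$. It would be interesting to know whether the value $2-\frac2{d+1}$ is attained for some fixed $s$, or only in the limit.

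Finally, the graphs in Theorem~\ref{thm:lower} are incidence graphs of points and thin slabs. They give no lower bound for exact point-hyperplane incidences, and we do not determine the exponent of that problem for large $s$. They do show that an improvement of the Apfelbaum--Sharir exponent that is uniform in $s$ must use a property of hyperplanes that fails for slabs, such as the forbidden induced patterns of \cite{MST}.

\end{document}
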